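\documentclass[a4paper,12pt,reqno]{amsart}
\title[Birch's theorem in even degree]{Birch's theorem for forms of even degree \\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\def\C{\mathbb C}
\def\K{\mathbb K}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\B#1{\mathbf{#1}}
\def\ol#1{\overline{\B{#1}}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\SO}{SO}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that any $R$ forms of degree at most $d$ over a number field $\K$, in at least $(2Rm)^{B(d)}$ variables, restrict to constant multiples of powers of $t_1^2+\dots+t_m^2$ on some $m$-dimensional subspace defined over $\K$. Nothing is assumed about the parity of the degrees, the singularities of the forms or the real places of $\K$, and one may take $B(d)=(4d)^{5d^2}$ for every $\K$. As an application we show that a smooth hypersurface of even degree contains a $\K$-rational linear space of prescribed dimension whenever it is sufficiently indefinite at every real place.
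\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems assert that an arbitrary system of forms over a number field $\K$ vanishes on a rational linear space once the number of variables is large enough. Peck \cite{Peck} proved this when $\K$ is totally imaginary, building on the diagonalisation method of Brauer \cite{Brauer}, and Birch \cite{Bir57} proved it for every $\K$ when all the degrees are odd. Wooley \cite{W98exp} made Birch's theorem explicit, with bounds of recursive type. Recently Lampert, Snowden and Ziegler \cite{LSZ} showed that the number of variables can be taken polynomial in the number of forms, with an unspecified exponent depending on the degree. The alternative that either the degree be odd or $\K$ be totally imaginary runs through the whole subject. It is, for instance, the hypothesis under which Brandes \cite[Theorem~1.2]{Bra} finds rational linear spaces on complete intersections by the circle method.

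In the remaining case, that of even degree over a field with a real place, the form $(x_1^2+\dots+x_s^2)^{d/2}$ shows that zeros need not exist. The purpose of this paper is to show that this example is contained in every other one, and thereby to give a version of Birch's theorem that holds for all degrees and all number fields. Set
\begin{align*}
    B(d)=(4d)^{5d^2}.
\end{align*}

\begin{thm}\label{thm:main}
Let $\K$ be a number field, and let $F^{(1)},\dots,F^{(R)}\in\K[x_1,\dots,x_s]$ be forms of positive degrees $d_1,\dots,d_R\le d$. Suppose that $m\ge2$ and
\begin{align*}
    s\ge(2Rm)^{B(d)}.
\end{align*}
Then there are linearly independent vectors $\B x_1,\dots,\B x_m\in\K^s$ and constants $c_1,\dots,c_R\in\K$, with $c_\rho=0$ whenever $d_\rho$ is odd, such that
\begin{align}\label{eq:round}
    F^{(\rho)}(t_1\B x_1+\dots+t_m\B x_m)=c_\rho(t_1^2+\dots+t_m^2)^{d_\rho/2}\qquad(1\le\rho\le R)
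\end{align}
identically in $t_1,\dots,t_m$.
\end{thm}

When the degrees are odd this is Birch's theorem, with a bound that is polynomial in $R$ and $m$, doubly exponential in $d$ and independent of $\K$. Peck's theorem follows too, because over a totally imaginary field a sum of $2m+3$ squares vanishes on a subspace of dimension $m$, although in that case the bounds of Wooley \cite{W98loc} are better. In even degree, taking $m=4$ shows that every form over $\Q$ in sufficiently many variables represents all the numbers $cn^{d/2}$ with $n\in\mathbb N$, for a suitable constant $c$. The example above shows that this set of values cannot be enlarged in general.

Over $\R$, the existence of a subspace satisfying \eqref{eq:round} is a polynomial analogue of Dvoretzky's theorem. It was conjectured by Gromov and Milman (see \cite{Mil}) and proved by Dol'nikov and Karasev \cite{DK} by topological methods. Theorem~\ref{thm:main} may thus also be read as an arithmetic form of their result. We obtain it as the case $T=1$ of a statement about several sets of variables. Write $Q(\B u)$ for the sum of the squares of the coordinates of a vector $\B u$.

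\begin{thm}\label{thm:multi}
Let $F^{(1)},\dots,F^{(R)}$ be forms over $\K$ of degree at most $d$ in $T$ blocks $\B x_1,\dots,\B x_T$ of $s$ variables each. Suppose that $m\ge2$ and $s\ge(2RmT)^{B(d)}$. Then there are injective linear maps $A_1,\dots,A_T:\K^m\to\K^s$ and polynomials $\Phi^{(\rho)}$ over $\K$ such that
\begin{align*}
    F^{(\rho)}(A_1\B u_1,\dots,A_T\B u_T)=\Phi^{(\rho)}(Q(\B u_1),\dots,Q(\B u_T))\qquad(1\le\rho\le R).
\end{align*}
\end{thm}

The proof follows the diagonalisation scheme of Brauer, as developed by Leep and Schmidt \cite{LS} and Wooley \cite{W98loc}, with one change. We do not try to make the forms vanish on a subspace, but only to make them \emph{divisible by $Q$} there. This problem has no real obstruction, since the average of a form over all rotations is divisible by $Q$. It is also a question of membership in an ideal, so Brauer's induction applies to it, and forms of both parities are treated alike. Dividing by $Q$ then lowers the degree by two, and we repeat. The circle method is needed only for systems of diagonal forms. \medskip

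It is natural to ask when a form of even degree does vanish on a rational linear space. For quadratic forms the answer is given by the signatures at the real places. Theorem~\ref{thm:multi} leads to a criterion of the same kind in every even degree, and this covers the case excluded in \cite[Theorem~1.2]{Bra} for smooth hypersurfaces.

\begin{thm}\label{thm:indef}
Let $\K$ be a number field with at least one real place, and let $F\in\K[x_1,\dots,x_s]$ be a non-singular form of even degree $d$. Suppose that for every real place $v$ the form $F$ is positive definite on some subspace of $\K_v^s$ of dimension
\begin{align*}
    L=(2m)^{3dB(d)},
\end{align*}
and negative definite on another subspace of the same dimension. Then $F$ vanishes on an $m$-dimensional subspace of $\K^s$.
\end{thm}

We shall see in \S\ref{s:lin} that a hypothesis of this type is also necessary. Some restriction on the singularities is needed as well, since $Q(\B x)^2-2Q(\B y)^2$ has no non-trivial zero over $\Q$. Theorems~\ref{thm:main} and~\ref{thm:multi} require no such restriction.

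Our bounds are certainly far from the truth. Counting parameters shows that \eqref{eq:round} requires $s\gg_d Rm^{d-1}$ for general forms of degree $d$, so polynomial growth in $R$ and $m$ cannot be avoided. The exponent $B(d)$, however, is much larger than $d-1$, and we have not tried to optimise it.

\section{Notation and Setting}\label{s:not}

Throughout, $\K$ is a number field and $\K_v$ is its completion at the place $v$. For a vector space $U$ over $\K$ we put $U_v=U\otimes_\K\K_v$. The zero polynomial counts as a form of every degree. We write $\SO_m$ for the special orthogonal group of $Q$ in $m$ variables. By the Cayley transform this is a rational variety, so it satisfies weak approximation. In particular, $\SO_m(\K)$ is dense in the product of the groups $\SO_m(\K_v)$ over the real places $v$.

We call a linear map $A:\K^m\to\K^s$ a \emph{similarity} if it is injective and
\begin{align*}
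    Q(A\B u)=c\,Q(\B u)
\end{align*}
for some $c\in\K$, where $c=0$ is permitted. Inclusions of coordinate subspaces are similarities, and so are compositions of similarities. Moreover, if $A_1,\dots,A_T:\K^m\to\K^M$ are similarities, $g_1,\dots,g_T\in\SO_m(\K)$ and $\B t\in\K^T\setminus\{\B0\}$, then
\begin{align}\label{eq:diag}
    \B u\mapsto(t_1A_1g_1\B u,\dots,t_TA_Tg_T\B u)
\end{align}
is a similarity from $\K^m$ to $\K^{TM}$.

For a system $\B G$ of $n$ forms in $s$ variables, let $\sing^*\B G$ be the affine variety of all points at which the Jacobian matrix of $\B G$ has rank less than $n$. A zero of $\B G$ is non-singular if it lies outside this variety.

We use three results from the literature. The first is Skinner's extension \cite[Corollary~1]{Sk97} to number fields of the main theorem of Birch \cite{Bir61}; see \cite{FM} and \cite{Bra} for the corrected treatment of the singular integral.

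\begin{lem}\label{l:skinner}
Let $\B G$ be a system of $n$ forms of degree $d\ge2$ in $s$ variables over $\K$, with
\begin{align*}
    s-\dim\sing^*\B G>2^{d-1}(d-1)n(n+1).
\end{align*}
If $\B G$ has a non-singular zero over every completion of $\K$, then it has a non-singular zero over $\K$.
\end{lem}

The second is due to Brink, Godinho and Rodrigues \cite{BGR}.

\begin{lem}\label{l:bgr}
Let $p^\tau$ be the exact power of the prime $p$ dividing $d$. Over any finite extension of $\Q_p$, a system of $n$ diagonal forms of degree $d$ in more than $(nd)^{2\tau+5}$ variables has a non-trivial zero.
\end{lem}

The third is the conical form of B\'ar\'any's colourful Carath\'eodory theorem \cite{Bar}.

\begin{lem}\label{l:barany}
Let $C_1,\dots,C_n\subseteq\R^n$ be non-empty, and suppose that $b$ lies in the convex cone generated by $C_i$ for every $i$. Then there are $c_i\in C_i$ such that $b$ is a non-negative linear combination of $c_1,\dots,c_n$.
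\end{lem}

\section{Application of the circle method}\label{s:circle}

In this section we solve the additive problem to which the theorems will be reduced. Let $U$ be a finite-dimensional vector space over $\K$. We call a finite family of vectors in $U$ \emph{balanced} if it spans $U$ and, for every real place $v$, the convex cone it generates is the whole of $U_v$. For positive integers $D$ and $d$ put
\begin{align*}
    \Delta=(2Dd)^{2d+3}.
\end{align*}

\begin{lem}\label{l:diag}
Suppose that $1\le\dim U\le D$, and that $(h_k)_{k\in I}$ is the disjoint union of $\Delta$ balanced families in $U$. Then the equation
\begin{align}\label{eq:add}
    \sum_{k\in I}t_k^dh_k=0
\end{align}
has a non-trivial solution over $\K$.
\end{lem}

\begin{proof}
Put $n=\dim U$. Since $|I|>n$, the case $d=1$ is linear algebra, so suppose that $d\ge2$. After choosing a basis, \eqref{eq:add} is a system $\B G$ of $n$ diagonal forms. A point $\B t$ lies in $\sing^*\B G$ only if the vectors $h_k$ with $t_k\ne0$ fail to span $U$. In that case each of the $\Delta$ families contains an index with $t_k=0$. Hence every point of $\sing^*\B G$ has at least $\Delta$ vanishing coordinates, and
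\begin{align*}
    |I|-\dim\sing^*\B G\ge\Delta>2^{d-1}(d-1)n(n+1).
\end{align*}
By Lemma~\ref{l:skinner} it remains to find, over each completion, a solution with fewer than $\Delta$ vanishing coordinates.

Let $v$ be real. The vector $-\sum_kh_k$ is a non-negative combination of the $h_k$, so there is a relation $\sum_k\lambda_kh_k=0$ in which every $\lambda_k$ is positive. We take $t_k=\lambda_k^{1/d}$.

Let $v$ be finite or complex. Then any set of $\Delta$ indices supports a non-trivial solution over $\K_v$. This is clear if $\K_v=\C$, and otherwise it follows from Lemma~\ref{l:bgr}, since $\tau\le d-1$. Choose a maximal collection of non-trivial solutions with pairwise disjoint supports. As the system is diagonal, their sum is again a solution, and by maximality it has fewer than $\Delta$ vanishing coordinates.
\end{proof}

The coefficients that arise in our application need not be balanced. We can arrange this by rotating them.

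\begin{lem}\label{l:rot}
Let $m\ge2$ and $d\ge1$, put $D=Rm^d$, and suppose that $T\ge(2Dd)^{2d+6}$. For $1\le k\le T$ and $1\le\rho\le R$ let $f_k^{(\rho)}\in\K[u_1,\dots,u_m]$ be a form of degree $d$. Then there exist $g_1,\dots,g_T\in\SO_m(\K)$ and $\B t\in\K^T\setminus\{\B0\}$ such that
\begin{align*}
    \sum_{k=1}^Tt_k^df_k^{(\rho)}(g_k\B u)\equiv0\pmod{Q(\B u)}\qquad(1\le\rho\le R).
\end{align*}
\end{lem}

\begin{proof}
Let $H$ be the space of $R$-tuples of forms of degree $d$ in $\B u$, taken modulo the tuples whose entries are divisible by $Q$. Then $\dim H\le D$, and $\SO_m(\K)$ acts on $H$ by substitution. We write the action as $h\mapsto h\circ g$. Let $h_k\in H$ be the class of $(f_k^{(1)},\dots,f_k^{(R)})$. We need a non-trivial solution of $\sum_kt_k^d\,(h_k\circ g_k)=0$, so we may assume that no $h_k$ is zero.

For a set $J$ of indices let $U(J)$ be the span of the $\SO_m(\K)$-orbits of the $h_k$ with $k\in J$. Choose disjoint sets $J_1,J_2,\dots$ successively, taking for $J_i$ a minimal subset of the set $J'$ of indices not yet used such that $U(J_i)=U(J')$. Each $J_i$ has at most $D$ elements. Since $T\ge2D^3\Delta$, we obtain at least $2D^2\Delta$ sets in this way. The spaces $U(J_i)$ are non-zero and form a decreasing sequence, so at least $2D\Delta$ of them are equal to a single space $U$. Put $n=\dim U$, and form $\Delta$ disjoint batches, each consisting of $2n$ sets $J_i$ with $U(J_i)=U$.

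We claim that the rotations $g_k$ belonging to any one batch can be chosen so that the vectors $h_k\circ g_k$ form a balanced family in $U$. Once this is shown, the result follows from Lemma~\ref{l:diag} on putting $t_k=0$ for all indices outside the batches.

Relabel the sets in the batch as $J_1,\dots,J_{2n}$. The orbits belonging to each $J_i$ span $U$, so we can select one vector from the orbits belonging to each of $J_1,\dots,J_n$ in such a way as to obtain a basis. This proves the claim when $\K$ has no real place.

Now let $v$ be a real place, and let $C_i\subseteq U_v$ be the union of the $\SO_m(\R)$-orbits of the $h_k$ with $k\in J_i$. Then $C_i$ spans $U_v$. Since $m\ge2$, the average of a real form of degree $d$ over $\SO_m(\R)$ is constant on the unit sphere. It is therefore zero when $d$ is odd and a multiple of $Q^{d/2}$ when $d$ is even. Thus every orbit in $H_v$ has mean zero, and a linear functional that is non-negative on $C_i$ must vanish on $C_i$. It follows that the convex cone generated by $C_i$ is the whole of $U_v$.

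Choose a basis $a_1,\dots,a_n$ of $U_v$ with $a_i\in C_i$. By Lemma~\ref{l:barany} there are $a_i\in C_i$ for $n<i\le2n$ such that $-(a_1+\dots+a_n)$ is a non-negative combination of $a_{n+1},\dots,a_{2n}$. The convex cone generated by $a_1,\dots,a_{2n}$ is then $U_v$. As the sets $J_i$ are disjoint, we have found rotations $g_{k,v}\in\SO_m(\R)$ for which the vectors $h_k\circ g_{k,v}$ generate $U_v$ as a convex cone. This is an open condition on the rotations. By weak approximation we may therefore choose $g_k\in\SO_m(\K)$ satisfying it at all real places at once, and the claim follows.
\end{proof}

\section{Diagonalisation modulo a sum of squares}\label{s:diag}

Put $a(0)=1$ and $a(j)=(4j)^{3j}$ for $j\ge1$. We consider the following assertion.
\begin{itemize}
\item[$(\mathrm P_j)$] Let $m\ge2$ and $s\ge(2Rm)^{a(j)}$. For any $R$ forms over $\K$ in $s$ variables, of degrees between $1$ and $j$, there is a similarity $A:\K^m\to\K^s$ such that $Q(\B u)$ divides $F(A\B u)$ for each of the forms $F$.
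\end{itemize}
The assertion $(\mathrm P_0)$ is trivial, as there are no forms to consider. The next lemma is the analogue of the step in Brauer's method that removes the mixed terms.

\begin{lem}\label{l:pass}
Let $d\ge1$ and $j\in\{d-1,d\}$, and assume $(\mathrm P_j)$. Let $F^{(1)},\dots,F^{(R)}$ be forms of degrees between $1$ and $d$ in $T$ blocks of $M$ variables each, where $m\ge2$ and
\begin{align*}
    M\ge\bigl(2R(Tm)^dm\bigr)^{a(j)}.
\end{align*}
Then there are similarities $A_1,\dots,A_T:\K^m\to\K^M$ and forms $f_k^{(\rho)}$ of degree $d$ such that
\begin{align}\label{eq:pass}
    F^{(\rho)}(A_1\B u_1,\dots,A_T\B u_T)\equiv\sum_{k=1}^Tf_k^{(\rho)}(\B u_k)\qquad(1\le\rho\le R)
\end{align}
modulo the ideal generated by $Q(\B u_1),\dots,Q(\B u_T)$. If $j=d$, all the $f_k^{(\rho)}$ may be taken to be zero.
\end{lem}

\begin{proof}
Sort the monomials according to the last block that occurs in them, and write
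\begin{align*}
    F^{(\rho)}=\sum_{k=1}^T\sum_{i=1}^dF^{(\rho)}_{k,i}(\B x_1,\dots,\B x_k),
\end{align*}
where $F^{(\rho)}_{k,i}$ is homogeneous of degree $i$ in $\B x_k$. We choose the maps $A_k$ in increasing order of $k$. Suppose that $A_1,\dots,A_{k-1}$ have been chosen, and expand
\begin{align*}
    F^{(\rho)}_{k,i}(A_1\B u_1,\dots,A_{k-1}\B u_{k-1},\B x_k)\qquad(1\le\rho\le R,\ 1\le i\le j)
\end{align*}
as polynomials in $\B u_1,\dots,\B u_{k-1}$. The coefficients are forms in $\B x_k$ of degrees between $1$ and $j$. Each of them is determined by $\rho$ and a monomial of degree less than $d$ in fewer than $Tm$ variables, so there are at most $R(Tm)^d$ of them. By $(\mathrm P_j)$ there is a similarity $A_k$ after which they all become divisible by $Q(\B u_k)$.

When all the maps have been chosen, every term $F^{(\rho)}_{k,i}$ with $i\le j$ lies in the ideal. If $j=d$ nothing else remains. If $j=d-1$, the remaining terms are the $F^{(\rho)}_{k,d}$, and these depend on the $k$-th block alone.
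\end{proof}

\begin{lem}\label{l:null}
The assertion $(\mathrm P_d)$ holds for every $d$.
\end{lem}

\begin{proof}
Let $d\ge1$ and assume $(\mathrm P_{d-1})$. Put
\begin{align*}
    X=2Rm,\qquad T=(2Rm^dd)^{2d+6},\qquad M=\bigl(2R(Tm)^dm\bigr)^{a(d-1)}.
\end{align*}
Since $2Rm^dd\le X^{2d}$, we have $T\le X^{16d^2}$, and hence $2R(Tm)^dm\le X^{d+1}T^d\le X^{18d^3}$. It follows that
\begin{align*}
    TM\le X^{34d^3a(d-1)}\le X^{a(d)}\le s.
\end{align*}
We may therefore restrict the forms to $TM$ of the coordinates and divide these into $T$ blocks of size $M$.

Apply Lemma~\ref{l:pass} with $j=d-1$, and then apply Lemma~\ref{l:rot} to the resulting forms $f_k^{(\rho)}$ to obtain $g_1,\dots,g_T$ and $\B t$. In \eqref{eq:pass} we substitute $\B u_k=t_kg_k\B u$. Each generator $Q(\B u_k)$ of the ideal becomes $t_k^2Q(\B u)$, and the right hand side becomes $\sum_kt_k^df_k^{(\rho)}(g_k\B u)$, which is divisible by $Q(\B u)$. The similarity \eqref{eq:diag} thus has the required property.
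\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:multi}]
We prove Theorem~\ref{thm:multi} by induction on $d$, with the additional conclusion that the maps $A_k$ are similarities. Put $B(0)=B(-1)=1$. For $d\le0$ the forms are constant and coordinate inclusions will do. Let $d\ge1$. Constant forms may be ignored. Put
\begin{align*}
    Y=2RmT,\qquad M=(2RmT^2)^{B(d-2)}\le Y^{2B(d-2)}.
\end{align*}
Then $2R(TM)^dM\le Y^dM^{d+1}\le Y^{5dB(d-2)}$. We also have
\begin{align*}
    5d\,a(d)B(d-2)\le(4d)^{3d+2}B(d-2)\le B(d),
\end{align*}
and therefore $s\ge(2R(TM)^dM)^{a(d)}$. By Lemma~\ref{l:null} we may apply Lemma~\ref{l:pass} with $j=d$, with blocks of size $s$ and with $M$ in the role of $m$. This gives similarities $A_k':\K^M\to\K^s$ and identities
\begin{align}\label{eq:cof}
    F^{(\rho)}(A_1'\B y_1,\dots,A_T'\B y_T)=\sum_{k=1}^TQ(\B y_k)\,G_k^{(\rho)}(\B y_1,\dots,\B y_T).
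\end{align}
Comparing homogeneous parts, we may take the $G_k^{(\rho)}$ to be forms of degree at most $d-2$. There are $RT$ of them, and they involve $T$ blocks of $M$ variables.

By the inductive hypothesis there are similarities $A_k'':\K^m\to\K^M$ such that the substitution $\B y_k=A_k''\B u_k$ turns every $G_k^{(\rho)}$ into a polynomial in $Q(\B u_1),\dots,Q(\B u_T)$. The same substitution turns $Q(\B y_k)$ into a constant multiple of $Q(\B u_k)$. In view of \eqref{eq:cof}, the similarities $A_k=A_k'A_k''$ are as required, and Theorem~\ref{thm:multi} follows.

Finally take $T=1$. A form of degree $d_\rho$ that is a polynomial in $Q$ is a constant multiple of $Q^{d_\rho/2}$ if $d_\rho$ is even, and is zero if $d_\rho$ is odd. This proves Theorem~\ref{thm:main}.
\end{proof}

\section{Linear spaces on indefinite hypersurfaces}\label{s:lin}

Let $F$ be a non-singular form of degree $d\ge2$ in $s$ variables, and put
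\begin{align*}
    r=\binom{m+d-1}{d}\le m^d,\qquad\ell=\binom{m+d-2}{d-1}\le m^{d-1}.
\end{align*}
For $\ol x=(\B x_1,\dots,\B x_m)$ write $\ol x(\B t)=t_1\B x_1+\dots+t_m\B x_m$. As in \cite{Bra}, the coefficients of $F(\ol x(\B t))$, regarded as a form in $\B t$, constitute a system $\B G$ of $r$ forms of degree $d$ in the $ms$ variables $\ol x$. The differential of $\B G$ at $\ol x$ is the map
\begin{align}\label{eq:diff}
    (\B w_1,\dots,\B w_m)\mapsto\sum_{j=1}^mt_j\,\B w_j\cdot\nabla F(\ol x(\B t)),
\end{align}
with values in the space of forms of degree $d$ in $\B t$. If $\ol x(\B t)=\B0$ for some $\B t\ne\B0$, then every form in the image vanishes at $\B t$. Hence the vectors of any $\ol x\notin\sing^*\B G$ are linearly independent.

The following lemma is of the kind used in \cite{HMP} to study linear spaces on smooth hypersurfaces. Dimensions are taken over an algebraically closed field containing the coefficients of $F$.

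\begin{lem}\label{l:sing}
For every linear subspace $\Lambda$, the variety $\Lambda^m\cap\sing^*\B G$ has codimension at least $\dim\Lambda-\ell+1$ in $\Lambda^m$.
\end{lem}

\begin{proof}
If \eqref{eq:diff} is not surjective, then the forms $(\partial F/\partial x_i)(\ol x(\B t))$ with $1\le i\le s$ do not span the $\ell$-dimensional space of forms of degree $d-1$ in $\B t$. They are therefore annihilated by a non-zero linear functional $\xi$.

Fix $\xi$, and let $\Sigma_\xi$ be the closed cone of all $\ol x\in\Lambda^m$ for which this happens. Powers of linear forms span the forms of degree $d-1$, so there is a linear form $\lambda=a_1t_1+\dots+a_mt_m$ with $\xi(\lambda^{d-1})\ne0$. A point $(a_1\B x,\dots,a_m\B x)$ with $\B x\in\Lambda$ lies in $\Sigma_\xi$ only if $\xi(\lambda^{d-1})\nabla F(\B x)=\B0$, and this forces $\B x=\B0$. Thus $\Sigma_\xi$ meets a subspace of dimension $\dim\Lambda$ only at the origin, and so it has codimension at least $\dim\Lambda$. The lemma follows on letting $\xi$ range over a projective space of dimension $\ell-1$.
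\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indef}]
Definiteness on the span of $L$ vectors is an open condition on those vectors. By weak approximation there are thus subspaces $\Lambda_+,\Lambda_-\subseteq\K^s$ of dimension $L$ on which $F$ is, respectively, positive definite and negative definite at every real place. Clearly $\Lambda_+\cap\Lambda_-=\{\B0\}$.

Put $M=2\ell+3$, so that $4M\le20m^{d-1}\le(2m)^{3d}$ and $L\ge(4M)^{B(d)}$. We apply Theorem~\ref{thm:multi} with $R=1$ and $T=2$, and with $M$ in the role of $m$, to the restriction of $F$ to $\Lambda_+\oplus\Lambda_-$. This gives injective linear maps $A_\pm:\K^M\to\Lambda_\pm$ and a binary form $\Phi$ of degree $d/2$ such that
\begin{align}\label{eq:binary}
    F(A_+\B u_1+A_-\B u_2)=\Phi(Q(\B u_1),Q(\B u_2)).
\end{align}

We claim that for every place $v$ the form $F$ vanishes on a subspace of $\K_v^s$ of dimension at least $\ell$. If $v$ is real, then $\Phi(1,0)>0>\Phi(0,1)$ in $\K_v$, so $\Phi(1,\theta^2)=0$ for some real number $\theta$. By \eqref{eq:binary}, the form $F$ vanishes on the image of the injective map $A_++\theta A_-$. If $v$ is not real, then every quadratic form over $\K_v$ in at least five variables is isotropic. Hence $Q$ vanishes on an $\ell$-dimensional subspace of $\K_v^M$, and $F$ vanishes on the image of this subspace under $A_+$. This proves the claim.

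Let $\Lambda\subseteq\K_v^s$ be such a subspace. Every point of $\Lambda^m$ is a zero of $\B G$, and by Lemma~\ref{l:sing} the singular ones lie in a proper subvariety. So $\B G$ has a non-singular zero over $\K_v$. Applying the same lemma to the whole space, and noting that $s\ge L\ge(2m)^{3d}$, we find that
\begin{align*}
    ms-\dim\sing^*\B G\ge s-\ell+1>2^{d-1}(d-1)r(r+1).
\end{align*}
Lemma~\ref{l:skinner} now provides a non-singular zero $\ol x$ of $\B G$ over $\K$. Its vectors are linearly independent, and $F$ vanishes on their span.
\end{proof}

We conclude with the converse mentioned in the introduction. Suppose that a non-singular real form $F$ of even degree vanishes on a real subspace $\Lambda$ of dimension at least $\ell$. By Lemma~\ref{l:sing}, the map $\ol x\mapsto F(\ol x(\B t))$ is a submersion at some real point of $\Lambda^m$, where it takes the value zero. Its image therefore contains both of the forms $\pm\varepsilon\,Q(\B t)^{d/2}$ for all small $\varepsilon>0$. Thus $F$ is positive definite on one subspace of dimension $m$ and negative definite on another. For fixed even $d$, the largest dimension of a $\K$-rational linear space on a smooth hypersurface is consequently determined, up to polynomial bounds in both directions, by the dimensions of the definite subspaces at the real places.

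\begin{thebibliography}{99}

\bibitem{Bar} I. B\'ar\'any, \emph{A generalization of Carath\'eodory's theorem}, Discrete Math. \textbf{40} (1982), 141--152.

\bibitem{Bir57} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika \textbf{4} (1957), 102--105.

\bibitem{Bir61} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1961/62), 245--263.

\bibitem{Bra} J. Brandes, \emph{Linear spaces on hypersurfaces over number fields}, arXiv:1610.08863.

\bibitem{Brauer} R. Brauer, \emph{A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. \textbf{51} (1945), 749--755.

\bibitem{BGR} D. Brink, H. Godinho and P. H. A. Rodrigues, \emph{Simultaneous diagonal equations over $\mathfrak p$-adic fields}, Acta Arith. \textbf{132} (2008), 393--399.

\bibitem{DK} V. L. Dol'nikov and R. N. Karasev, \emph{Dvoretzky type theorems for multivariate polynomials and sections of convex bodies}, Geom. Funct. Anal. \textbf{21} (2011), 301--318.

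\bibitem{FM} C. Frei and M. Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika \textbf{63} (2017), 92--123.

\bibitem{HMP} J. Harris, B. Mazur and R. Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem{LSZ} A. Lampert, A. Snowden and T. Ziegler, \emph{Polynomial bounds for Birch's theorem}, arXiv:2512.00697.

\bibitem{LS} D. B. Leep and W. M. Schmidt, \emph{Systems of homogeneous equations}, Invent. Math. \textbf{71} (1983), 539--549.

\bibitem{Mil} V. D. Milman, \emph{A few observations on the connections between local theory and some other fields}, Geometric aspects of functional analysis (1986/87), Lecture Notes in Math. \textbf{1317}, Springer, 1988, 283--289.

\bibitem{Peck} L. G. Peck, \emph{Diophantine equations in algebraic number fields}, Amer. J. Math. \textbf{71} (1949), 387--402.

\bibitem{Sk97} C. M. Skinner, \emph{Forms over number fields and weak approximation}, Compositio Math. \textbf{106} (1997), 11--29.

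\bibitem{W98exp} T. D. Wooley, \emph{An explicit version of Birch's theorem}, Acta Arith. \textbf{85} (1998), 79--96.

\bibitem{W98loc} T. D. Wooley, \emph{On the local solubility of Diophantine systems}, Compositio Math. \textbf{111} (1998), 149--165.

\end{thebibliography}

\end{document}
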